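\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\MM}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\AAA}{\mathbb A}
\newcommand{\oo}{\mathfrak o}
\newcommand{\rr}{\mathfrak r}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\tev}{\widetilde{\operatorname{ev}}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Sharp Maslov class rigidity]{Sharp Maslov class rigidity for displaceable Lagrangian submanifolds via the universal cover}
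\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a displaceable aspherical Lagrangian submanifold of a closed or convex symplectic manifold has minimal Maslov number one or two. No monotonicity, rationality, orientability or spin hypothesis is needed. The disc that we detect has area at most the displacement energy, and its boundary has a large centralizer. For a product of negatively curved manifolds it follows that the minimal Maslov number is exactly one, and that some factor is a nonorientable surface. We also obtain a sharp bound for displaceable Lagrangian submanifolds with $\pi_2=0$.

The proof encodes holomorphic discs as a curved deformation of a twisted group algebra of the fundamental group, and shows that displaceability forces a nonzero element of this algebra to be a Hochschild coboundary.
\end{abstract}

\maketitle

\section{Introduction}

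A Lagrangian submanifold which can be moved off itself by a Hamiltonian flow must bound discs of positive area, \cite{gr,ch}. This paper is about the Maslov indices of such discs. Lagrangian submanifolds $L\subset(M,\om)$ will be closed and connected. We write $\mu\colon\pi_2(M,L)\to\Z$ for the Maslov class and $N_L\ge0$ for the generator of its image.

The earliest restrictions on $N_L$ are those of Viterbo \cite{vi} and Polterovich \cite{po} in $\R^{2n}$, and those of Oh \cite{oh} for monotone Lagrangians. Kerman and \c{S}irik\c{c}i found a bound in other ambient manifolds which does not require $L$ to be monotone. They call $L$ {\bf split hyperbolic} if it is diffeomorphic to a product $P_1\times\dots\times P_k$ of manifolds of dimension at least two which carry metrics of negative sectional curvature.

\begin{Theorem}[\cite{ks}]\label{old}
Let $(M^{2n},\om)$ be closed or convex. Suppose that $c_1$ is a multiple of $\om$ on $\pi_2(M)$, and that the positive values of $\om$ on $\pi_2(M)$ have infimum $r>0$. If $L$ is split hyperbolic and has displacement energy less than $r/2$, then $1\le N_L\le n+2$, and $N_L\le n+1$ when $L$ is orientable.
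\end{Theorem}

Kerman \cite{ke} refined this in symplectically aspherical manifolds. Split hyperbolic manifolds are aspherical, and for aspherical $L$ the natural extension of Audin's conjecture predicts that $N_L\in\{1,2\}$. This has been established under several different extra hypotheses. Damian \cite{da} proved it for monotone Lagrangians, and Cieliebak and Mohnke \cite{cm} proved it for tori in $\C^n$ and $\C P^n$. Fukaya \cite{fu} outlined an argument for oriented, relatively spin Lagrangians, which also yields a loop whose centralizer has finite index. Irie \cite{ir} carried this argument out in $\C^n$. Y.~Li \cite{yl} extended it to Liouville manifolds with $c_1=0$ and a cyclic dilation, and Faisal and Y.~Li \cite{fl} obtained area bounds in Liouville domains. Beyond the aspherical case, S.~Li \cite{sl1} showed that an oriented spin Lagrangian in $\C^n$ with $\pi_2=0$ has nonzero Maslov class, and anticipated an extension to displaceable Lagrangians in geometrically bounded manifolds. His approach is developed further for $\C^n$ in \cite{sl2}.

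Our aim is to prove the predicted bound with displaceability as the only further hypothesis on $L$.

\subsection{Statement and discussion of results}

The ambient manifold $(M,\om)$ will have dimension $2n$ and will be {\bf tame}, that is, closed or geometrically bounded. As explained in \S\ref{tame}, this covers the convex manifolds of Theorem \ref{old}. The {\bf displacement energy} $e(L)$ is the infimum of the Hofer norms of the Hamiltonians whose time one maps displace $L$. For $w\in\pi_2(M,L)$, let $Z(\p w)$ be the centralizer in $\pi_1(L)$ of the boundary of $w$. We write $\cd$ for cohomological dimension.

\begin{Theorem}\label{thm}
Let $L$ be a displaceable aspherical Lagrangian submanifold of a tame symplectic manifold $(M^{2n},\om)$. Then there is a class $w\in\pi_2(M,L)$ with $0<\om(w)\le e(L)$ for which one of the following holds:
\begin{enumerate}
\item[(a)] $\mu(w)=1$ and $\cd Z(\p w)\ge n-1$;
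\item[(b)] $\mu(w)=2$, $\p w\ne1$, and $Z(\p w)$ has finite index in $\pi_1(L)$.
\end{enumerate}
In particular $N_L\in\{1,2\}$, and $N_L=2$ if $L$ is orientable.
\end{Theorem}

For the Lagrangians of Theorem \ref{old} this determines $N_L$, and shows that the orientable case does not occur.

\begin{Corollary}\label{split}
If $L=P_1\times\dots\times P_k$ is a displaceable split hyperbolic Lagrangian submanifold of a tame symplectic manifold, then $N_L=1$ and one of the $P_j$ is a nonorientable surface.
\end{Corollary}

\begin{proof}
Write $\p w=(\gamma_1,\dots,\gamma_k)$. This element is nontrivial in case (b) by assertion, and in case (a) because $\mu(w)\equiv w_1(L)(\p w)$ modulo two. A nontrivial element of $\pi_1(P_j)$ has infinite cyclic centralizer, \cite{pr}. Hence
\[
\cd Z(\p w)\le n-\sum_{\gamma_j\ne1}(\dim P_j-1)\le n-1 .
\]
A subgroup of finite index has cohomological dimension $n$, so (b) is impossible. By (a), exactly one $\gamma_j$ is nontrivial and $\dim P_j=2$. This $\gamma_j$ reverses orientation.
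\end{proof}

In \cite{ks} it is asked whether a six-dimensional symplectic manifold can contain a displaceable hyperbolic Lagrangian. By Corollary \ref{split}, a tame one cannot.

\begin{Example}
Givental \cite{gi} embeds each nonorientable surface $P$ with $\chi(P)<0$ and $\chi(P)\equiv0$ modulo four as a Lagrangian in $\C^2$. For any closed $Q$, the product $P\times Q\subset\C^2\times T^*Q$ is displaceable. So alternative (a), and the situation of Corollary \ref{split}, occur in every dimension $n\ge4$ as well as for $n=2$. Alternative (b) occurs for product tori in $\C^n$, and for a circle in $\C$ the area bound is an equality.
\end{Example}

The same construction gives information when the universal cover $\wt L$ is not contractible.

\begin{Theorem}\label{gen}
Let $L$ be a displaceable Lagrangian submanifold of a tame symplectic manifold, and assume that $\wt L$ is spin. Then there is a class $w\in\pi_2(M,L)$ with $0<\om(w)\le e(L)$ such that
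\[
H_{2-\mu(w)}(\wt L;\R)\ne0\quad\text{or}\quad H_{\mu(w)-1}(\wt L;\R)\ne0 .
\]
\end{Theorem}

If $\pi_2(L)=0$, then $\wt L$ is spin and $H_2(\wt L;\R)=0$, so that $\mu(w)\ne0$. We obtain the extension anticipated in \cite{sl1}, without its orientability and spin hypotheses and with a bound.

\begin{Corollary}\label{pi2}
Let $L$ be a displaceable Lagrangian submanifold of a tame symplectic manifold with $\pi_2(L)=0$. If $d$ is the top degree in which $H_*(\wt L;\R)$ is nonzero, then $1\le N_L\le\max\{2,d+1\}\le n+1$.
\end{Corollary}

The bound is attained by the spheres $S^{2m-1}\subset\C^m\times\C P^{m-1}$ of \cite{alp}, for which $N_L=2m$. The condition on $\pi_2$ cannot be dropped, since $S^1\times S^2$ embeds in $\C^3$ with vanishing Maslov class, \cite{eems}.

\begin{Remark}
Several ideas in the proof come from earlier work. Floer theory with coefficients in the group ring of $\pi_1(L)$ appears in \cite{da,ab}. The curved algebra below is a de Rham counterpart of the deformation of the chains on the based loop space that was proposed by Abouzaid and constructed for $\C^n$ in \cite{sl1}. Our degree count is modelled on Fukaya's count in the free loop space \cite{fu}, and the use of orientation lines as coefficients follows \cite{za}. We work with differential forms on the universal cover and convert the displacement into a change of almost complex structure. As a result we need no chain model of a loop space, and no moduli spaces other than those of ordinary holomorphic discs. For these we rely on the virtual techniques of Fukaya, Oh, Ohta and Ono, in the form stated in Theorem \ref{fooo}.
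\end{Remark}

\subsection{Organization}
Section 2 collects conventions and the results on moduli spaces that we quote. In Section 3 we use a displacing Hamiltonian to build a family of almost complex structures on $M\times\C$. Section 4 treats orientations and the twisted group algebra which they define. In Section 5 we state Theorem \ref{model}, which compares the two ends of the family algebraically, and deduce Theorems \ref{thm} and \ref{gen} from it. Theorem \ref{model} is proved in Section 6, and Section 7 contains some extensions.

\section{Preliminaries}

\subsection{Tame manifolds and Hamiltonian flows}\label{tame}
On a tame manifold we fix a compatible almost complex structure $J$ which is tame at infinity. The metric $\om(\cdot,J\cdot)$ is then complete, and Gromov compactness holds for discs with boundary on $L$.

A compact convex manifold becomes tame when the positive half of the symplectization of its boundary is attached, and this does not change $\pi_2(M,L)$. If $M$ is exhausted by compact convex domains, we first pass to one that contains $L$ and the support of a displacing isotopy. Our results thus hold for all convex manifolds, with $e(L)$ measured in that domain.

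Hamiltonian vector fields are defined by $i_{X_H}\om=-dH_t$ and are assumed to have compact support. The Hofer norm is $\|H\|=\int_0^1(\max H_t-\min H_t)\,dt$. After a change of time, which preserves the norm, we may assume that $H_t=0$ for $t$ near $0$ and $1$.

\subsection{Moduli spaces of discs}\label{moduli}
Let $N$ be a Lagrangian submanifold of a tame manifold $(X,\widehat\om)$. Let $J_\lambda$, for $\lambda$ in a compact interval $I$, be a smooth family of $\widehat\om$-tame almost complex structures. We assume that outside a compact set they agree with a fixed one which is tame at infinity.

For $\beta\in H_2(X,N;\Z)$ and $k\ge0$, let $\MM_{k+1}(\beta)$ be the space of pairs $(\lambda,u)$, where $u$ is a stable $J_\lambda$-holomorphic disc in the class $\beta$ with cyclically ordered boundary marked points $z_0,\dots,z_k$. Set $\ev_i(\lambda,u)=(\lambda,u(z_i))\in I\times N$.

Let $G$ be the monoid generated by the classes of these discs, and set $E(\beta)=\widehat\om(\beta)$. By Gromov compactness, $G$ has finitely many elements below any energy level, and there is an $\epsilon>0$ with $E\ge\epsilon$ on $G\smallsetminus\{0\}$. The {\bf weight} of $(k,\beta)$ is $E(\beta)+k\epsilon$.

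\begin{Theorem}[Fukaya--Oh--Ohta--Ono]\label{fooo}
Fix $W>0$. The spaces $\MM_{k+1}(\beta)$ of weight at most $W$ carry Kuranishi structures with corners and, after collaring and thickening, CF-perturbations with the following properties.
\begin{enumerate}
\item[{\bf(K1)}] The maps $\ev_i$ are strongly smooth. The map $\ev_0$ is strongly submersive with respect to the perturbation, and has relative dimension $\mu(\beta)+k-2$.
\item[{\bf(K2)}] The boundary of $\MM_{k+1}(\beta)$ consists of the part over $\p I$ and the spaces
\[
\MM_{k_1+1}(\beta_1)\;{}_{\ev_i}\!\times_{\ev_0}\MM_{k_2+1}(\beta_2),
\]
where $k_1+k_2=k+1$, $\beta_1+\beta_2=\beta$ and $1\le i\le k_1$. On these spaces the perturbation restricts to the fiber product perturbation.
\item[{\bf(K3)}] $\MM_{k+1}(0)$ is empty for $k\le1$, and $\MM_3(0)=I\times N$ is unperturbed.
\item[{\bf(K4)}] Given orientations, and for a sufficiently small perturbation parameter, the integration along the fiber $(\ev_0)_!$ is defined. It commutes with restriction to $\p I$ and satisfies Stokes' formula. For a fiber product as in {\bf(K2)}, the pull-push map is the composite of those of the factors.
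\end{enumerate}
\end{Theorem}

The Kuranishi structures are those of \cite[Theorem 2.16]{fooo3}. The perturbations are those of \cite[Proposition 22.3]{fooo2} and its parametrized version in the same chapter, and {\bf(K4)} is the content of \cite[Chapters 9 and 10]{fooo2}. In these references $N$ is relatively spin. That assumption serves only to orient the moduli spaces, and plays no part in the construction of the charts or of the perturbations. We do not make it. We will apply {\bf(K4)} to compactly supported forms on oriented open subsets, and keep track of the orientations in Section 4.

\section{A special family of almost complex structures}

From now on $L\subset M$ is displaceable. Let $G_J\subset H_2(M,L;\Z)$ be the monoid generated by the classes of stable $J$-holomorphic discs. The areas of its elements form a closed discrete set. We can therefore fix a Hamiltonian $H$ which displaces $L$ and is such that
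\begin{equation}\label{gap}
\text{no element of $G_J$ has area in the interval $(e(L),\|H\|]$.}
\end{equation}
Let $D\subset\C$ be the closed unit disc, and set
\[
X=M\times\C,\qquad N=L\times\p D .
\]
A class $\beta\in H_2(X,N;\Z)$ has a degree $\deg\beta$, given by its projection to $H_2(\C,\p D)$, and an area $a(\beta)$, given by integrating $\om$ over its projection to $M$. Let $\beta_*$ be the class of $\{pt\}\times D$. It has degree one, area zero and Maslov index two. We regard $G_J$ as a set of classes of degree zero.

The next result is Gromov's graph construction \cite{gr}, together with the energy estimate used in \cite{ch,oh2}.

\begin{Proposition}\label{family}
There is a product symplectic form $\widehat\om$ on $X$, and a family $J_\lambda$, $\lambda\in I=[0,\lambda_1]$, as in \S\ref{moduli}, with the following properties.
\begin{enumerate}
\item[{\bf(J1)}] Every element of $G$ has nonnegative degree. Those of degree zero form $G_J$.
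\item[{\bf(J2)}] Every $\beta\in G$ of degree one has $a(\beta)\ge-\|H\|$.
\item[{\bf(J3)}] No stable $J_{\lambda_1}$-holomorphic disc has degree one and $a\le0$.
\item[{\bf(J4)}] Every stable $J_0$-holomorphic disc of degree one with $a\le0$ has class $\beta_*$. At $\lambda=0$ the space $\MM_1(\beta_*)$ is regular, and $\ev_0$ maps it diffeomorphically onto $N$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Identify $D\smallsetminus\{\pm1\}$ conformally with $\R\times[0,1]$, with coordinates $(s,t)$. Let $\chi\colon\R\to[0,1]$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Set $\chi_\lambda(s)=\chi(\lambda-\sqrt{1+s^2})$. Define $J_\lambda$ to be $J$ on $TM$, and put
\[
J_\lambda\p_s=\p_t+\chi_\lambda X_H,\qquad J_\lambda\p_t=-\p_s-\chi_\lambda JX_H .
\]
This agrees with $J\oplus i$ outside a compact subset of $M\times\operatorname{int}D$, and we extend it by $J\oplus i$. Note that $J_0=J\oplus i$.

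The projection to $\C$ is holomorphic, so degrees are nonnegative and components of degree zero are $J$-holomorphic curves in fibers. This gives {\bf(J1)}. A stable disc of degree one has exactly one other component. It is the graph of a map $u\colon(D,\p D)\to(M,L)$ with
\[
\p_su+J(\p_tu-\chi_\lambda X_H(u))=0 .
\]
Since $\chi_\lambda$ increases for $s\le0$ and decreases for $s\ge0$, integration by parts gives
\[
\int|\p_su|^2\,ds\,dt=\int u^*\om+\int\chi_\lambda'(s)H_t(u)\,ds\,dt\le\int u^*\om+\|H\| .
\]
The remaining components have nonnegative area, so {\bf(J2)} follows.

Suppose that there are stable discs of degree one with $a\le0$ for arbitrarily large $\lambda$. Their graph components satisfy $\int|\p_su|^2\le\|H\|$, while $\chi_\lambda=1$ on intervals of unbounded length. So there are paths $t\mapsto u(s,t)$ from $L$ to $L$ for which $\int_0^1|\p_tu-X_H(u)|^2dt$ tends to zero. A subsequence converges uniformly to a trajectory of $X_H$ from $L$ to $L$, which is impossible. Hence {\bf(J3)} holds for some large $\lambda_1$.

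For $\lambda=0$, a stable disc with $a\le0$ projects to a constant in $M$. In degree one, with one marked point, it is therefore a disc $\{x\}\times D$ with a marked point on its boundary. Its linearized operator is the sum of the standard operators for $(\C^n,\R^n)$ and $(TD,T\p D)$, which are surjective. This proves {\bf(J4)}.

Finally, $J_\lambda-J\oplus i$ is a bounded map from $T\C$ to $TM$, uniformly for $\lambda\in I$. So $\widehat\om=\om\oplus\kappa\,dx\wedge dy$ tames every $J_\lambda$ when $\kappa$ is large.
\end{proof}

We will need only the finite set of classes $S=S_0\cup S_1$, where
\[
S_0=\{\beta\in G\mid\deg\beta=0,\ a(\beta)\le\|H\|\},\qquad
S_1=\{\beta\in G\mid\deg\beta=1,\ a(\beta)\le0\}.
\]
By {\bf(J1)} and {\bf(J2)}, if a sum of elements of $G$ lies in $S$ then so does each summand. It is therefore consistent to discard all terms whose class is not in $S$, and we will do so. In particular, we discard any term with two factors from $S_1$, and any term of class $\beta_*+\beta$ with $\beta\in G\smallsetminus\{0\}$. By \eqref{gap},
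\begin{equation}\label{area}
0<a(\beta)\le e(L)\qquad\text{for all }\beta\in S_0\smallsetminus\{0\}.
\end{equation}

\section{Orientation relations}

Assume from now on that $\wt L$ is spin, as it is when $L$ is aspherical. Then so is $\wt N=\wt L\times\R$. All lines in this section are $\Z_2$-graded, and tensor factors are permuted according to the Koszul rule.

\subsection{Orientation lines}
Let $c\colon\p D\to N$ be a loop. Extend $c^*TN\otimes\C$ to a complex bundle over $D$. Consider a Cauchy--Riemann operator acting on those sections which have boundary values in $c^*TN$ and vanish at the base point $1\in\p D$. Its index is the Maslov index of the extension. Let $\oo(c)$ be the real line generated by the orientations of its determinant. We recall the standard properties of these lines; see \cite[Chapter 8]{fooo1}, \cite[Section 11]{se} and \cite{za}.

\begin{enumerate}
\item[{\bf(O1)}] The line $\oo(c)$ is canonically independent of the extension, and defines a local system of parity $w_1(N)(c)$ on the loop space. Indeed, two extensions differ by attaching a sphere, whose operator has a complex orientation, and the identifications involved are unique up to homotopy because $\pi_2$ of a unitary group vanishes.
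\item[{\bf(O2)}] The monodromy of $\oo$ around a loop of based loops is the value of $w_2(N)$ on the corresponding element of $\pi_2(N)$.
\item[{\bf(O3)}] Suppose that a loop $c'$ based at $c(z)$ is inserted into $c$ at $z$. Linear gluing gives an isomorphism $\oo(c)\otimes\oo(c')\cong\oo(c\#_zc')$ which depends continuously on $(c,z,c')$. The isomorphism for an iterated insertion does not depend on the order of the insertions.
\end{enumerate}
The last statement reflects the fact that the operator on a nodal disc is an extension of the operator for $c$ by the operator for $c'$, and that determinants of extensions are associative.

To describe the orientations of the moduli spaces, view the disc as the upper half plane with $z_0=\infty$. Let $\mathbf z_i$, $\mathbf t$ and $\mathbf d$ be the odd lines which orient the real coordinate $z_i$, the translations and the dilations. Set
\[
\rr_k=\mathbf d^{-1}\otimes\mathbf t^{-1}\otimes\mathbf z_1\otimes\dots\otimes\mathbf z_k .
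\]
The orientation line of the fibers of $\ev_0\colon\MM_{k+1}(\beta)\to I\times N$ at $u$ is then $\rr_k\otimes\oo(\p u)$. Near a boundary face in {\bf(K2)}, the bubble $u''$ is glued to the disc $u'$ by the substitution $z=z_i'+\tau z''$, with $\tau>0$ small. A translation of $u''$ is compensated by a change of $z'_i$, and a dilation of $u''$ by a change of $\tau$. This gives the following description of the boundary orientation; compare \cite[\S8.3]{fooo1} and, for nonorientable Lagrangians, \cite{kes}.
\begin{enumerate}
\item[{\bf(O4)}] On each boundary face, the orientation lines are compared by {\bf(O3)} on the factors $\oo$, by cancelling $\mathbf t''$ against $\mathbf z'_i$, and by cancelling $\mathbf d''$ against the normal line.
\end{enumerate}

\subsection{A twisted group algebra}
Let $\Gamma\cong\pi_1(L)\times\Z$ be the deck group of $\wt N$, acting on the right. For $g\in\Gamma$, consider the space of all paths in $\wt N$ which run from some point $\wt x$ to $\wt xg$. It fibers over $\wt N$ with fiber homotopy equivalent to the based loop space of $\wt N$. So it is connected, and its fundamental group is a quotient of $\pi_2(N)$. These paths project to loops in $N$. By {\bf(O2)}, the local system $\oo$ is trivial on this space, and so it determines a single line. Let $R_g$ be the dual of that line, and set $R=\bigoplus_{g\in\Gamma}R_g$.

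Now let $c$ be a loop with marked points $z_1,\dots,z_k$, in this order after the base point. Lift $c$ to a path from $\wt x_0$ to $\wt x_0\gamma$, and let $\wt x_i$ be the point of the lift at $z_i$. Given $g_1,\dots,g_k\in\Gamma$, put
\begin{equation}\label{lifts}
\wt y_i=\wt x_i\,g_1\cdots g_{i-1}.
\end{equation}
Insert into $c$, at each $z_i$, the projection of a path from $\wt y_i$ to $\wt y_ig_i$. The new loop lifts to a path from $\wt x_0$ to $\wt x_0\gamma g_1\cdots g_k$. Dualizing {\bf(O3)}, we get an even isomorphism
\begin{equation}\label{rho}
\rho\colon R_{g_1}\otimes\dots\otimes R_{g_k}\longrightarrow\oo(c)\otimes R_{\gamma g_1\cdots g_k}.
\end{equation}
It does not depend on the inserted paths, since these vary in connected spaces. The last assertion of {\bf(O3)} gives the following relation.
\begin{enumerate}
\item[{\bf(O5)}] If a marked loop $c''$ is inserted at the $i$th marked point of $c'$, then the map $\rho$ of the resulting loop is obtained by substituting the map $\rho$ of $c''$ into the $i$th input of the map $\rho$ of $c'$.
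\end{enumerate}
For a constant loop we have $\oo(c)=\R$. Taking $k=2$ gives isomorphisms $R_g\otimes R_h\to R_{gh}$, which are associative by {\bf(O5)}. Thus $R$ is a $\Z_2$-graded algebra with a unit $1\in R_1$, in which any generator $r_g$ of $R_g$ is invertible.

For $\beta$ in the image of $\pi_2(X,N)\to H_2(X,N;\Z)$, let $\Pi(\beta)$ be the set of $g\in\Gamma$ whose paths project to boundaries of discs of class $\beta$. These sets are invariant under conjugation, and they satisfy $\Pi(\beta)\Pi(\beta')\subset\Pi(\beta+\beta')$ and $\Pi(\beta)^{-1}=\Pi(-\beta)$. Hence $K=\Pi(0)$ is a normal subgroup, and $\beta\mapsto\Pi(\beta)$ is a homomorphism to the center of $\Gamma/K$. For $\sigma\in\Gamma/K$ set $R_\sigma=\bigoplus_{g\in\sigma}R_g$. Since $w_1\equiv\mu$ on boundaries of discs, each $R_\sigma$ has a single parity $|\sigma|$, and $|\Pi(\beta)|\equiv\mu(\beta)$.

A multilinear map between $\Gamma/K$-graded spaces is of {\bf type $\beta$} if it sends inputs of degrees $\sigma_1,\dots,\sigma_k$ to degree $\Pi(\beta)\sigma_1\cdots\sigma_k$. Types add under composition.

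\subsection{Hochschild cochains}
Let $C^k_\beta$ be the space of maps $R^{\otimes k}\to R$ of type $\beta$, and let $\delta\colon C^k_\beta\to C^{k+1}_\beta$ be the Hochschild differential of the graded algebra $R$. A cochain is {\bf normalized} if it vanishes whenever one of its inputs is $1$. We say that $\beta\in S_0$ is {\bf essential} if it is the image of some $w\in\pi_2(M,L)$ which satisfies (a) or (b) of Theorem \ref{thm}.

\begin{Lemma}\label{hoch}
\begin{enumerate}
\item If $x\in C^k_\beta$ and $\delta x$ is normalized, then $x-\delta y$ is normalized for some $y\in C^{k-1}_\beta$.
\end{enumerate}
Suppose in addition that $L$ is aspherical and that $\beta\in S_0$ is not essential.
\begin{enumerate}
\setcounter{enumi}{1}
\item If $\mu(\beta)=2$, then every cocycle in $C^0_\beta$ is a real multiple of $1$.
\item If $\mu(\beta)=1$, then every cocycle in $C^1_\beta$ lies in $\delta C^0_\beta$.
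\end{enumerate}
\end{Lemma}

\begin{proof}
The inclusion of the normalized cochains is a homotopy equivalence, \cite[\S1.5]{lo}. The homotopy only inserts units, so it preserves types. This gives (1).

For $\beta\in S_0$, the elements of $\Pi(\beta)$ correspond to the boundaries of the classes $w\in\pi_2(M,L)$ that represent $\beta$. Their centralizers in $\Gamma$ are isomorphic to $Z(\p w)\times\Z$, and have the same index as $Z(\p w)$.

In (2), a cocycle is a central element of $R$ which lies in $R_{\Pi(\beta)}$. Its support is finite and invariant under conjugation. So each element of the support has a centralizer of finite index. Since (b) fails, the support is contained in $\{1\}$.

In (3), a cocycle is an odd derivation $x$ of $R$. Let $\Gamma$ act on $R_{\Pi(\beta)}$ by $g\cdot v=(-1)^{|r_g|}r_gvr_g^{-1}$. Then $g\mapsto x(r_g)r_g^{-1}$ is a group cocycle with values in this module, and it is a coboundary exactly when $x\in\delta C^0_\beta$. The module is a direct sum, over the conjugacy classes $[\gamma]\subset\Pi(\beta)$, of modules induced from one-dimensional representations of the centralizers $Z_\Gamma(\gamma)$. Now $N$ is a closed aspherical manifold of dimension $n+1$. Poincar\'e duality and Shapiro's lemma give
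\[
H^1(\Gamma;R_{\Pi(\beta)})\cong\bigoplus_{[\gamma]}H_n(Z_\Gamma(\gamma);\R_\gamma)
\]
for certain one-dimensional representations $\R_\gamma$. Since (a) fails, we have $\cd Z_\Gamma(\gamma)\le(n-2)+1$, and every summand vanishes.
\end{proof}

\section{Curved algebras and the proof of Theorem \ref{thm}}

Fix a large $W$, and let $\Xi$ be the finite set of pairs $(k,\beta)\ne(0,0)$ of weight at most $W$ with $\beta\in S$. Let $V=\bigoplus V^j_\sigma$ be a vector space graded by $j\ge0$ and $\sigma\in\Gamma/K$, where $V^j_\sigma$ has parity $j+|\sigma|$. Multilinear maps are composed using the Koszul signs of the suspension of $V$. We write $x\circ y$ for the sum of the substitutions of $y$ into the inputs of $x$, and $[x,y]$ for the graded commutator of this product.

A {\bf structure} on $V$ is a collection $m$ of maps $m_{k,\beta}\colon V^{\otimes k}\to V$, for $(k,\beta)\in\Xi$, such that $m_{k,\beta}$ has type $\beta$ and changes $j$ by $2-k-\mu(\beta)$, and
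\[
m\circ m=0 .
\]
A {\bf morphism} from $(V,m)$ to $(V',m')$ is a collection $f$ of maps $f_{k,\beta}\colon V^{\otimes k}\to V'$, of type $\beta$ and changing $j$ by $1-k-\mu(\beta)$, such that
\begin{equation}\label{mor}
f\circ m=\sum_{l\ge0}m'_l(f,\dots,f).
\end{equation}
Both equations are imposed in each index $(k,\beta)\in\Xi$. Every factor has weight at least $\epsilon$, so each such equation is a finite sum which involves only indices in $\Xi$. These are the truncated filtered $A_\infty$ algebras and homomorphisms of \cite{fooo1}.

Order $\Xi$ first by $E(\beta)$ and then by $k$, breaking ties arbitrarily. A morphism with $V=V'$ and $f_{1,0}=\id$ is called a {\bf formal isomorphism}. Induction on this order shows that it is invertible. It also shows that, given $m$ and any collection $f$ with $f_{1,0}=\id$, there is a unique structure $m'$ for which \eqref{mor} holds. We call $m'$ the transport of $m$ by $f$.

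Set
\[
\HH^j_\sigma=H^j(\wt N;R_\sigma)=\operatorname{Hom}\big(H_j(\wt L;\R),R_\sigma\big),\qquad\HH=\bigoplus_{j,\sigma}\HH^j_\sigma .
\]
Note that $\HH^0=R$.

\begin{Theorem}\label{model}
For every sufficiently large $W$ there are structures $m^0$ and $m^1$ on $\HH$, and a formal isomorphism $f$ from $m^0$ to $m^1$, such that:
\begin{enumerate}
\item for both structures, $m_{1,0}=0$ and $m_{2,0}$ restricts on $\HH^0$ to the product of $R$, up to the suspension sign;
\item $m^1_{k,\beta}=0$ for all $\beta\in S_1$;
\item $m^0_{k,\beta}=0$ for all $\beta\in S_1\smallsetminus\{\beta_*\}$, and $q=m^0_{0,\beta_*}$ is a nonzero element of $R$.
\end{enumerate}
\end{Theorem}

\subsection{Proof of Theorem \ref{gen} assuming Theorem \ref{model}}
Suppose that the conclusion fails. Every element of $S_0$ is the image of a class in $\pi_2(M,L)$, so \eqref{area} gives
\[
\HH^{2-\mu(\beta)}=\HH^{\mu(\beta)-1}=0\qquad\text{for all }\beta\in S_0\smallsetminus\{0\}.
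\]
The second group also vanishes for $\beta=0$. Consider equation \eqref{mor} in the index $(0,\beta_*)$.

Its left side is the sum of the terms $f_{1,\beta'}(m^0_{0,\beta})$ with $\beta+\beta'=\beta_*$. For $\beta\in S_0$ we have $m^0_{0,\beta}\in\HH^{2-\mu(\beta)}$, and so these terms vanish. By (3), the left side equals $q$.

By (2), each nonzero term on the right side contains a factor $f_{0,\beta'}$ with $\beta'\in S_1$. The other classes in that term add up to $\beta=\beta_*-\beta'\in S_0$. Since $\mu(\beta')=2-\mu(\beta)$, this factor lies in $\HH^{1-\mu(\beta')}=\HH^{\mu(\beta)-1}=0$. Hence $q=0$, a contradiction.\qed

\subsection{Proof of Theorem \ref{thm} assuming Theorem \ref{model}}
Since $L$ is aspherical, $\HH=R$ is concentrated in degree $j=0$. So in each class $\beta$ a structure has only one component, and the same is true of a morphism:
\[
m_\beta\in C_\beta^{2-\mu(\beta)},\qquad f_\beta\in C_\beta^{1-\mu(\beta)}.
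\]
Likewise, the defining equations in class $\beta$ are vacuous except in arities $3-\mu(\beta)$ and $2-\mu(\beta)$. Choose $W$ so that $\Xi$ contains all $(k,\beta)\ne(0,0)$ with $\beta\in S$ and $k\le3+\max_S|\mu|$. Then the equations hold in every arity, and we can forget about $W$. The component of class zero of $m^0$ and $m^1$ is the product of $R$, and the bracket with it is $\delta$, up to sign. Normalized cochains are closed under the bracket, and the bracket of $1\in C^0$ with a normalized cochain is zero.

By \eqref{area}, it suffices to find an essential class in $S_0$. Assume that there is none.

\medskip
\noindent{\bf Step 1: A normal form.}
We claim that, after transport by a formal isomorphism with classes in $S_0$, the components $m^0_\beta$ with $\beta\in S_0\smallsetminus\{0\}$ satisfy:
\begin{itemize}
\item $m^0_\beta\in\R\cdot1$ if $\mu(\beta)=2$;
\item $m^0_\beta=0$ if $\mu(\beta)=1$;
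\item $m^0_\beta$ is normalized if $\mu(\beta)\le0$.
\end{itemize}
The components with $\mu(\beta)\ge3$ vanish automatically. We treat the classes in order of increasing energy. The structure equation in class $\beta$ reads
\begin{equation}\label{mc}
\pm\,\delta m^0_\beta=\frac12\sum_{\substack{\beta'+\beta''=\beta\\ \beta',\beta''\ne0}}[m^0_{\beta'},m^0_{\beta''}] .
\end{equation}
By the inductive hypothesis, the only nonzero terms on the right are brackets of normalized cochains of arity at least two. So the right side is normalized, and it vanishes unless its arity is at least three.

If $\mu(\beta)=2$, then $m^0_\beta$ is therefore a cocycle, and it is a multiple of $1$ by Lemma \ref{hoch}(2). If $\mu(\beta)=1$, it is again a cocycle, and it equals $\delta y$ by Lemma \ref{hoch}(3). If $\mu(\beta)\le0$, then $m^0_\beta-\delta y$ is normalized for some $y$ by Lemma \ref{hoch}(1). In the last two cases $y\in C_\beta^{1-\mu(\beta)}$. Transport by $\id\pm y$ subtracts $\delta y$ from $m^0_\beta$, and otherwise changes only components of higher energy. This proves the claim.

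The part of $m^0$ with classes in $S_1$ is still equal to $q$, because classes $\beta_*+\beta$ with $\beta\ne0$ are discarded. Let $m$ denote the part with classes in $S_0$. It is itself a structure, and $m^0=m+q$.

\medskip
\noindent{\bf Step 2: The element $q$ is a coboundary.}
We still have a formal isomorphism $f$ from $m^0$ to $m^1$. Let $f'$ be its part with classes in $S_0$. Transport $m^1$ by the inverse of $f'$, and compose $f$ with this inverse. The new $m^1$ still has no components in $S_1$, and the new $f$ has the form $\id+\xi$, where $\xi$ has classes in $S_1$. The part of \eqref{mor} in $S_0$ now says that $m^1=m$. The part in $S_1$ says that $q+\xi\circ m=m\circ\xi$, that is,
\begin{equation}\label{exact}
q=[m,\xi].
\end{equation}

\medskip
\noindent{\bf Step 3: Normalizing the primitive.}
We claim that $\xi$ in \eqref{exact} can be taken to be normalized. Suppose that its components of energy less than $E(\beta)$ are normalized, for some $\beta\in S_1$. By \eqref{exact} and Step 1, $\delta\xi_\beta$ is a sum of brackets of normalized cochains, together with $\pm q$ if $\beta=\beta_*$. So it is normalized. By Lemma \ref{hoch}(1), $\xi_\beta-\delta y$ is normalized for some $y$. Replace $\xi$ by $\xi\mp[m,y]$. This preserves \eqref{exact}, since $[m,[m,y]]=0$. It normalizes $\xi_\beta$, and otherwise changes only components of higher energy. The claim follows by induction.

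\medskip
\noindent{\bf Step 4: The contradiction.}
The part of \eqref{exact} of arity zero and class $\beta_*$ is
\[
q=\sum_{\beta+\beta'=\beta_*}\big(m_{1,\beta}(\xi_{0,\beta'})-\xi_{1,\beta'}(m_{0,\beta})\big).
\]
By Step 1, each $m_{1,\beta}$ vanishes and each $m_{0,\beta}$ is a multiple of $1$. By Step 3, $\xi_{1,\beta'}(1)=0$. Hence $q=0$, which contradicts Theorem \ref{model}.

So there is a class $w$ as claimed. The statements about $N_L$ follow, since Maslov indices are even when $L$ is orientable.\qed

\section{Proof of Theorem \ref{model}}

\subsection{Overview}
We use the moduli spaces of the family in Proposition \ref{family} to define a structure on a space of $R$-valued forms on $I\times\wt N$. Restriction to the two ends of $I$ gives two structures on forms on $\wt N$. We then transfer all three to cohomology, where the restriction maps become formal isomorphisms.

\subsection{The complexes}
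For a manifold $Y$, let $\Omega^j(Y;R_\sigma)$ be the space of families $(\alpha_g)_{g\in\sigma}$, with $\alpha_g\in\Omega^j(Y)\otimes R_g$, such that over any compact subset of $Y$ only finitely many $\alpha_g$ are nonzero. No condition is imposed on the growth of the forms. Set
\[
\AAA=\bigoplus_{j,\sigma}\Omega^j(I\times\wt N;R_\sigma),\qquad A=\bigoplus_{j,\sigma}\Omega^j(\wt N;R_\sigma).
\]
The sheaves $\Omega^*(\,\cdot\,;R_\sigma)$ form a fine resolution of the constant sheaf $R_\sigma$. Hence both complexes have cohomology $\HH$, and the restrictions $\AAA\to A$ to the two ends of $I$ induce the identity on $\HH$. We view an element of $\AAA$ as a form on $I\times\wt N\times\Gamma$ with values in the line $R_g$ over the component labelled by $g$.

\subsection{The operations}
Let $\wt\MM_{k+1}(\beta)$ be the covering space of $\MM_{k+1}(\beta)$ whose points are the tuples $(\lambda,u,\wt x_0,g_1,\dots,g_k)$, where $\wt x_0$ is a lift of $u(z_0)$ and $g_i\in\Gamma$. The boundary of $u$ is a marked loop, so it determines an element $\gamma\in\Pi(\beta)$ and points $\wt y_i$ as in \eqref{lifts}. Define maps to $I\times\wt N\times\Gamma$ by
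\[
\tev_0=(\lambda,\wt x_0,\gamma g_1\cdots g_k),\qquad\tev_i=(\lambda,\wt y_i,g_i)\quad(1\le i\le k).
\]

These maps depend on $u$ only through the homotopy classes of the boundary arcs between consecutive marked points. Those classes define a continuous lift of the evaluation maps to a covering space of $N^{k+1}$. Such a lift extends uniquely from the zero set of a Kuranishi chart to the germ of a neighborhood. It is therefore compatible with coordinate changes, and is inherited by collars and thickenings. The same holds for the locally constant isomorphisms $\rho$ of \eqref{rho}. So the Kuranishi structures and perturbations pull back to the spaces $\wt\MM_{k+1}(\beta)$, and the maps $\tev_i$ satisfy {\bf(K1)}.

For $\alpha_1,\dots,\alpha_k\in\AAA$, the form $\rho(\tev_1^*\alpha_1\wedge\dots\wedge\tev_k^*\alpha_k)$ takes values in $\oo(\p u)\otimes\tev_0^*R$. After we tensor it with an element of $\rr_k$, it is twisted by the orientation line of the fibers of $\tev_0$, and so it can be integrated along them. We set
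\begin{equation}\label{ops}
m_{k,\beta}(\alpha_1,\dots,\alpha_k)=(\tev_0)_!\,\rho(\tev_1^*\alpha_1\wedge\dots\wedge\tev_k^*\alpha_k)
\end{equation}
for $(k,\beta)\ne(1,0)$, and $m_{1,0}=d$.

To see that \eqref{ops} is defined, let $\wt x_0$ range over a compact set. Since $\MM_{k+1}(\beta)$ is compact, $\gamma$ takes finitely many values and each $\wt x_i$ ranges over a compact set. Only finitely many $g_1$ then meet the support of $\alpha_1$. Hence $\wt y_2$ ranges over a compact set and only finitely many $g_2$ occur, and so on. Thus the integrand has compact support over this set, and the output is again a locally finite family.

We can now cut off the inputs and the output to small balls in $I\times\wt N\times\Gamma$, which leaves a finite sum over each compact set. The part of $\wt\MM_{k+1}(\beta)$ that is mapped into given balls projects injectively onto an open subset of $\MM_{k+1}(\beta)$. This subset is oriented by $\rho$, once we choose generators of $\rr_k$ and of the lines $R_g$ involved and orient the output ball. So each summand is an integral of the kind described in {\bf(K4)}, and the formulas stated there apply to \eqref{ops}.

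The map $m_{k,\beta}$ has type $\beta$ because $\gamma\in\Pi(\beta)$. By {\bf(K1)}, it changes the form degree by $2-k-\mu(\beta)$.

\begin{Lemma}\label{relations}
The maps $m_{k,\beta}$ form a structure on $\AAA$. They restrict to a structure on $A$ at each end of $I$, and the restriction maps are morphisms.
\end{Lemma}

\begin{proof}
We first fix the signs. When orientation lines are graded by dimension, integration along the fiber is an even operation, and the composition formula involves only Koszul signs. Since $\rho$ is even, \eqref{ops} is an even map $\rr_k\otimes\AAA^{\otimes k}\to\AAA$. Equivalently, it is an even map
\[
\mathbf d^{-1}\otimes(\mathbf z_1\otimes\AAA)\otimes\dots\otimes(\mathbf z_k\otimes\AAA)\longrightarrow\mathbf t\otimes\AAA .
\]
Identify $\mathbf z_i\otimes\AAA$ and $\mathbf t\otimes\AAA$ with the suspension of $\AAA$, and fix one generator of $\mathbf d$ for all $(k,\beta)$. Then $m_{k,\beta}$ is an odd map on the suspension.

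By Stokes' formula, $[d,m_{k,\beta}]$ is the integral over the boundary of the fibers of $\tev_0$. This boundary consists of the lifts of the fiber products in {\bf(K2)}. Consider a nodal disc with components $u'$ and $u''$, joined at the $i$th marked point of $u'$, together with data $\wt x_0,g_1,\dots,g_k$. Give $u''$ the labels $g_i,\dots,g_{i+k_2-1}$. Lift its root to the point reached at the node by the path from $\wt x_0$ with the first $i-1$ insertions. Give $u'$ the remaining labels, and at the node the label $\gamma''g_i\cdots g_{i+k_2-1}$. This identifies the lifted face with
\[
\wt\MM_{k_1+1}(\beta_1)\;{}_{\tev_i}\!\times_{\tev_0}\wt\MM_{k_2+1}(\beta_2),
\]
compatibly with all the other evaluation maps.

By {\bf(O5)}, the integrand on this face is the composite of the integrands of the two factors. By {\bf(O4)}, the orientation of the face is obtained by pairing the output suspension $\mathbf t''$ with the input suspension $\mathbf z'_i$, and $\mathbf d''$ with the normal line. The composition formula therefore shows that the face contributes the substitution of $m_{k_2,\beta_2}$ into the $i$th input of $m_{k_1,\beta_1}$, with its Koszul sign, multiplied by a sign which is the same for all faces. Reversing the generator of $\mathbf d$ reverses this sign relative to $[d,m_{k,\beta}]$. With the appropriate generator we get $m\circ m=0$.

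The last assertion holds because $(\tev_0)_!$ commutes with restriction to $\p I$.
\end{proof}

By {\bf(K3)}, up to the suspension sign, $m_{2,0}$ is given by
\[
(\alpha\alpha')_g(\wt x)=\sum_{g_1g_2=g}\alpha_{g_1}(\wt x)\wedge\alpha'_{g_2}(\wt xg_1).
\]
On constant functions this is the product of $R$.

\subsection{Passing to cohomology}
The following is the standard decomposition of an $A_\infty$ algebra into a minimal part and a contractible part; see \cite{ka} and \cite[\S5.4]{fooo1}. We give the proof in the form that we need.

\begin{Lemma}\label{transfer}
Let $m$ be a structure on $V$ with $m_{1,0}=d$, and let $H(V)$ be the cohomology of $d$. There is a structure $m^H$ on $H(V)$, with $m^H_{1,0}=0$ and with $m^H_{2,0}$ induced by $m_{2,0}$. There are morphisms in both directions between $m$ and $m^H$ whose $(1,0)$ components induce the identity of $H(V)$. Moreover:
\begin{enumerate}
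\item if $m$ has no components in $S_1$, then neither does $m^H$;
\item if $m$ has no components in $S_1\smallsetminus\{\beta_*\}$, then neither does $m^H$, and $m^H_{0,\beta_*}=[m_{0,\beta_*}]$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose graded chain maps $i\colon H(V)\to V$ and $p\colon V\to H(V)$ which induce the identity, and a homotopy of type $0$ from $ip$ to $\id$. Call an operation reduced if it has the form $i\,x\,p^{\otimes k}$. Since $pi=\id$, composites of reduced operations are reduced. We make each $m_{k,\beta}$ other than $d$ reduced, following the order on $\Xi$.

The structure equation expresses $[d,m_{k,\beta}]$ as a sum of composites of earlier operations, which are reduced. So $[d,m_{k,\beta}]=i\,x\,p^{\otimes k}$ for some $x$. Composing with $p$ on the left and $i^{\otimes k}$ on the right gives $x=0$. Thus $m_{k,\beta}$ is a chain map, and it is homotopic to the reduced operation $ip\,m_{k,\beta}(ip)^{\otimes k}$ by a homotopy $y$ of type $\beta$. We take $y=0$ if $m_{k,\beta}=0$. Transport by $\id\pm y$ replaces $m_{k,\beta}$ by this reduced operation, and changes only later components.

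At the end, set $m^H_{k,\beta}=p\,m_{k,\beta}\,i^{\otimes k}$. This is a structure, and $i$ and $p$ are morphisms with no further components. Composing them with the formal isomorphism just constructed gives the required morphisms.

Under the hypothesis of (1), no step creates a component in $S_1$. Under that of (2), any new component in $S_1$ has class $\beta_*+\beta$ with $\beta\in G$, and it is discarded unless $\beta=0$. The steps that precede $(0,\beta_*)$ do not change $m_{0,\beta_*}$: those of class zero have arity at least two, and the others would need a nonzero component in $S_1\smallsetminus\{\beta_*\}$ to affect it. This proves (2).
\end{proof}

\subsection{Completion of the proof of Theorem \ref{model}}
Apply Lemma \ref{transfer} to $\AAA$, and to the structures on $A$ at $\lambda=0$ and at $\lambda=\lambda_1$. We obtain structures $m^I$, $m^0$ and $m^1$ on $\HH$, which satisfy assertion (1) of the theorem. The two composite morphisms
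\[
(\HH,m^I)\longrightarrow\AAA\longrightarrow A\longrightarrow(\HH,m^\nu),\qquad\nu=0,1,
\]
have $(1,0)$ component equal to the identity. So they are formal isomorphisms. Let $f$ be the inverse of the first followed by the second.

By {\bf(J3)}, the moduli spaces with classes in $S_1$ are empty at $\lambda=\lambda_1$. Lemma \ref{transfer}(1) then gives assertion (2).

By {\bf(J4)}, the moduli spaces with classes in $S_1\smallsetminus\{\beta_*\}$ are empty at $\lambda=0$. The space $\MM_1(\beta_*)$ has no boundary there, so its fiber integral is a locally constant function. By Stokes' formula this function does not depend on the perturbation. The space is regular and $\ev_0$ is a diffeomorphism, so we may compute with the trivial perturbation. We find that $m_{0,\beta_*}$ is a constant generator of $R_g$, where $g$ is the deck transformation given by $\{pt\}\times\p D$. Its class in $\HH^0=R$ is nonzero, and Lemma \ref{transfer}(2) gives assertion (3).\qed

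\section{Generalizations}

We close with some consequences of the freedom in the choice of $M$ and $L$. First, products of completed convex manifolds are tame, and a closed manifold with no nonconstant contractible closed geodesics is aspherical. So Theorem \ref{thm} also covers the products considered in the last section of \cite{ks}, and no incompressibility assumption is needed.

Next, call $L$ {\bf stably displaceable} if $L\times S^1$ is displaceable in $M\times T^*S^1$. Passing to this product does not change the relative $\pi_2$ or the homotopy type of the universal cover. It raises both $n$ and the cohomological dimension of each centralizer by one. Applying our theorems to the product gives the following.

\begin{Corollary}
Theorems \ref{thm} and \ref{gen} and Corollaries \ref{split} and \ref{pi2} hold for stably displaceable Lagrangian submanifolds, with $e(L)$ replaced by $e(L\times S^1)$.
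\end{Corollary}

In projective space the hypothesis of displaceability can be removed.

\begin{Corollary}
Every aspherical Lagrangian submanifold $L$ of $\C P^n$ has $N_L\in\{1,2\}$. If $L$ is split hyperbolic, then $N_L=1$.
\end{Corollary}

\begin{proof}
The preimage $\Lambda$ of $L$ in $S^{2n+1}$ is an aspherical Lagrangian in $\C^{n+1}$, and so it is displaceable. There are isomorphisms
\[
\pi_2(\C^{n+1},\Lambda)\cong\pi_2(S^{2n+1},\Lambda)\cong\pi_2(\C P^n,L).
\]
They preserve the Maslov index, because along the sphere the pair $(T\C^{n+1},T\Lambda)$ is the sum of the pullback of $(T\C P^n,TL)$ and a trivial pair. The first statement now follows from Theorem \ref{thm}.

For the second, suppose that $N_L=2$. Then alternative (b) holds for $\Lambda$. The image of $\p w$ in $\pi_1(L)$ has a centralizer of finite index, so it is trivial, as in the proof of Corollary \ref{split}. Hence $\p w$ is a power of the fiber class. The fiber bounds a disc of Maslov index $2n+2$, so $\mu(w)$ is a multiple of $2n+2$. This contradicts $\mu(w)=2$.
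\end{proof}

Two limitations should be noted. The homology class of the disc $w$ that we detect is a sum of classes of $J$-holomorphic curves, but we do not show that it is represented by a single holomorphic disc. Also, Theorem \ref{gen} does not treat Lagrangians whose universal cover is not spin, since for these the lines $R_g$ cannot be defined.

\begin{thebibliography}{99}

\bibitem{ab} M. Abouzaid, Nearby Lagrangians with vanishing Maslov class are homotopy equivalent, \emph{Invent. Math.} 189 (2012).

\bibitem{alp} M. Audin, F. Lalonde, L. Polterovich, Symplectic rigidity: Lagrangian submanifolds, in \emph{Holomorphic curves in symplectic geometry}, Birkh\"auser, 1994.

\bibitem{ch} Yu. Chekanov, Lagrangian intersections, symplectic energy, and areas of holomorphic curves, \emph{Duke Math. J.} 95 (1998).

\bibitem{cm} K. Cieliebak, K. Mohnke, Punctured holomorphic curves and Lagrangian embeddings, \emph{Invent. Math.} 212 (2018).

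\bibitem{da} M. Damian, Floer homology on the universal cover, Audin's conjecture and other constraints on Lagrangian submanifolds, \emph{Comment. Math. Helv.} 87 (2012).

\bibitem{eems} T. Ekholm, Y. Eliashberg, E. Murphy, I. Smith, Constructing exact Lagrangian immersions with few double points, \emph{Geom. Funct. Anal.} 23 (2013).

\bibitem{fl} S. Faisal, Y. Li, Lagrangian capacity and chain level string topology, arXiv:2606.20051.

\bibitem{fu} K. Fukaya, Application of Floer homology of Lagrangian submanifolds to symplectic topology, in \emph{Morse theoretic methods in nonlinear analysis and in symplectic topology}, Springer, 2006.

\bibitem{fooo1} K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP, 2009.

\bibitem{fooo2} K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, \emph{Kuranishi structures and virtual fundamental chains}, Springer, 2020.

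\bibitem{fooo3} K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, Construction of Kuranishi structures on the moduli spaces of pseudo-holomorphic disks: II, \emph{Adv. Math.} (2024); arXiv:1808.06106.

\bibitem{gi} A. Givental, Lagrangian imbeddings of surfaces and unfolded Whitney umbrella, \emph{Funct. Anal. Appl.} 20 (1986).

\bibitem{gr} M. Gromov, Pseudo holomorphic curves in symplectic manifolds, \emph{Invent. Math.} 82 (1985).

\bibitem{ir} K. Irie, Chain level loop bracket and pseudo-holomorphic disks, \emph{J. Topol.} 13 (2020).

\bibitem{ka} H. Kajiura, Noncommutative homotopy algebras associated with open strings, \emph{Rev. Math. Phys.} 19 (2007).

\bibitem{kes} O. Kedar, J. Solomon, The Fukaya $A_\infty$ algebra of a non-orientable Lagrangian, arXiv:2211.05439; $A_\infty$ relations in orientor calculus on moduli of stable disk maps, arXiv:2211.05117.

\bibitem{ke} E. Kerman, Action selectors and Maslov class rigidity, arXiv:0901.1352.

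\bibitem{ks} E. Kerman, N. \c{S}irik\c{c}i, Maslov class rigidity for Lagrangian submanifolds via Hofer's geometry, \emph{Comment. Math. Helv.} 85 (2010); arXiv:0808.1422.

\bibitem{sl1} S. Li, The topology of Lagrangian submanifolds via open-closed string topology, arXiv:2604.08481.

\bibitem{sl2} S. Li, Floer theory on based loops and fundamental groups of Lagrangians in $\C^n$, arXiv:2611.06574.

\bibitem{yl} Y. Li, Aspherical Lagrangian submanifolds, Audin's conjecture and cyclic dilations, arXiv:2308.05086.

\bibitem{lo} J.-L. Loday, \emph{Cyclic homology}, Springer, 1992.

\bibitem{oh} Y.-G. Oh, Floer cohomology, spectral sequences, and the Maslov class of Lagrangian embeddings, \emph{Internat. Math. Res. Notices} (1996).

\bibitem{oh2} Y.-G. Oh, Gromov--Floer theory and disjunction energy of compact Lagrangian embeddings, \emph{Math. Res. Lett.} 4 (1997).

\bibitem{po} L. Polterovich, Monotone Lagrange submanifolds of linear spaces and the Maslov class in cotangent bundles, \emph{Math. Z.} 207 (1991).

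\bibitem{pr} A. Preissmann, Quelques propri\'et\'es globales des espaces de Riemann, \emph{Comment. Math. Helv.} 15 (1943).

\bibitem{se} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, EMS, 2008.

\bibitem{vi} C. Viterbo, A new obstruction to embedding Lagrangian tori, \emph{Invent. Math.} 100 (1990).

\bibitem{za} F. Zapolsky, The Lagrangian Floer-quantum-PSS package and canonical orientations in Floer theory, arXiv:1507.02253.

\end{thebibliography}

\end{document}
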